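\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times,mdframed}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Sweep}{\mathsf{Sweep}}
\newcommand{\Poll}{\mathsf{Poll}}
\newcommand{\Vote}{\mathsf{Vote}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Almost-Linear Size Circuits Tolerating Worst-Case Faults at Any Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

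\begin{document}
\maketitle

\begin{abstract}
We compile every Boolean circuit of size $s$ into a circuit of size $s\cdot 2^{O(\sqrt{\log s})}$ that stays correct when an adversary controls any $s$ of its gates. The input and output are encoded with a fixed linear code, the faults may be placed anywhere, and the depth grows by the same factor as the size. Hence $k$ worst-case faults can be tolerated with $(s+k)^{1+o(1)}$ gates. In comparison, replication uses $ks$ gates, and schemes that protect each time step use at least $k$ times the depth. As a corollary, we determine the cost of self-correction for every Boolean function and every $k$, up to a subpolynomial factor. If $f$ depends on $n$ variables and has circuit size $L(f)$, then its smallest $k$-self-correcting circuit has size $(L(f)+kn)^{1+o(1)}$.

The main ingredient is a recursion in which a shallow, well-protected controller hands pieces of the computation to smaller circuits, checks their answers, and reassigns the pieces that fail. The controller is itself faulty and may be unable to agree on which pieces are finished. We show that it makes progress without such agreement.
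\end{abstract}

\section{Introduction}
The question of how many extra gates reliability requires goes back to von Neumann~\cite{vN56}. We study it for worst-case faults, where the only restriction on the adversary is the total number of gates that it controls.

\begin{definition}\label{def:model}
A circuit is an acyclic network of input nodes and gates, with some gates marked as outputs. Each gate computes a Boolean function of at most two nodes, and fan-out is unrestricted. The size is the number of nodes. An \emph{execution on $y$ with $k$ faults} is an assignment of bits to the nodes in which the inputs equal $y$ and all but at most $k$ gates have the value prescribed by the nodes they read. The exceptional gates are called \emph{faulty}.
\end{definition}

The adversary thus knows the circuit and the input, and chooses both the locations and the values of the faults. A fault on a wire can be charged to the gate that reads it. A single output gate cannot be trusted, so the output must be redundant. Following Spielman~\cite{Spi96}, we let the input and output be words of an error-correcting code that does not depend on the function being computed. A compiler in this model has three parameters:
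\begin{enumerate}
\item Tolerance: the number $k$ of faults that the compiled circuit survives.
\item Size: the size of the compiled circuit, in terms of $k$ and the original size $s$.
\item Depth: the depth of the compiled circuit, in terms of the original depth $\Delta$.
\end{enumerate}
Running $2k+1$ copies of the circuit gives size $O(ks)$. Coded computation does much better on wide circuits~\cite{Spi96,ABG26}, but it protects every layer against all $k$ faults and so uses at least $k\Delta$ gates. For a sequential computation, with $\Delta$ close to $s$, this is no better than replication.

\subsection{Additive Overhead}
Must every step of a long computation pay for every fault? The adversary cannot attack all the steps with its whole budget, but the wiring is fixed before it chooses where to attack. Our main result is that the two costs essentially add.

\begin{theorem}\label{thm:main}
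For every large enough $s$ there are an integer $t\geq s$ and a linear code $\Enc\colon\{0,1\}^s\to\{0,1\}^{\ell}$, of length $\ell\leq s\cdot 2^{O(\sqrt{\log s})}$ and distance greater than $2t$, for which the following holds. Given a circuit $C$ of size at most $s$ and depth $\Delta\geq1$, one can construct in time $\mathrm{poly}(s)$ a circuit $C^*$ such that:
\begin{enumerate}
\item $C^*$ has size at most $s\cdot 2^{O(\sqrt{\log s})}$ and depth at most $\Delta\cdot 2^{O(\sqrt{\log s})}$.
\item If $y$ is within Hamming distance $t$ of $\Enc(x)$, then in every execution of $C^*$ on $y$ with $s$ faults, the output is within distance $t$ of $\Enc(C(x))$.
\end{enumerate}
Here $x$ and $C(x)$ are padded with zeros to length $s$.
\end{theorem}

So the adversary may control as many gates as the original circuit has. Using $s+k$ in place of $s$ gives size $(s+k)^{1+o(1)}$ for any number $k$ of faults. The input and output have the same code and the same error bound, so compiled circuits can be composed.

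\paragraph{Outline of the proof of Theorem~\ref{thm:main}:}
There are three components. The first evaluates shallow circuits on a grid of processors, a few of which are faulty (Section~\ref{sec:grid}). It uses known ideas. The second lets the grid examine a word that comes from an untrusted source (Section~\ref{sec:check}). The third, which is our main contribution, uses the grid as a controller that assigns work to smaller copies of the whole construction (Section~\ref{sec:rec}).

\subsection{Consequences}\label{sec:cons}
We first consider uncoded inputs. A circuit is \emph{$k$-self-correcting} for $f\colon\{0,1\}^n\to\{0,1\}$ if, in every execution on every $x$ with $k$ faults, more than half of its outputs equal $f(x)$. Let $L_k(f)$ be the least size of such a circuit, and let $L(f)$ be the usual circuit size of $f$.

\begin{corollary}\label{cor:self}
For every $f$ that depends on all of its $n\geq 1$ variables and every $k\geq1$,
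\[
\Omega\big(L(f)+kn\big)\;\leq\; L_k(f)\;\leq\;\big(L(f)+kn\big)\cdot 2^{O(\sqrt{\log(L(f)+k)})}.
\]
\end{corollary}

A \emph{short-circuit} fault can only make a gate copy one of its inputs. In this model a single output is possible, and Kleitman, Leighton and Ma~\cite{KLM97} achieve size $O(k\cdot L(f)+k^{\log_2 3})$. We remove the factor $k$ that multiplies $L(f)$.

\begin{corollary}\label{cor:short}
Every $f\colon\{0,1\}^n\to\{0,1\}$ has a single-output circuit that is correct under any $k$ short-circuit faults and has size $(L(f)+kn)^{1+o(1)}+O(k^{\log_2 3})$.
\end{corollary}

Finally, a gate is \emph{$p$-noisy} if its value is flipped with probability $p$, independently of all other gates.

\begin{corollary}\label{cor:noise}
There is $p_0>0$ such that for $p\leq p_0$, every circuit $C$ of size $s$ can be simulated by $s\cdot2^{O(\sqrt{\log s})}$ many $p$-noisy gates with failure probability $2^{-s}$. The simulation takes $\Enc(x)$ as input, and $C(x)$ is recovered from its output by a decoder that depends only on $s$.
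\end{corollary}

A circuit of $S$ such gates outputs any given word with probability at least $p^S$. For fixed $p>0$, the error exponent in Corollary~\ref{cor:noise} is therefore within a subpolynomial factor of the best possible for its size.

\begin{remark}
We do not know whether the factor $2^{O(\sqrt{\log s})}$ can be made polylogarithmic. Removing it altogether would have a surprising consequence. Valiant~\cite{Val77} showed that deleting a suitable $j/L$ fraction of the edges of an acyclic graph of depth below $2^L$ leaves depth below $2^{L-j}$. By fixing the heads of these edges to $0$, a circuit of size $S$ that tolerates $\delta S$ faults can be replaced by one of depth $O(S^{1-\delta/2})$. Suppose a constant $\delta$ were possible at size $s^{1+o(1)}$, for a code that, like ours, is encoded and decoded in size $s^{1+o(1)}$ and depth $s^{o(1)}$. Then every circuit of size $s$ would have an equivalent of size $s^{1+o(1)}$ and depth $s^{1-\Omega(1)}$.
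\end{remark}

\subsection{History of the Problem}
\subsubsection{Random Faults}
Independent faults can be handled with a logarithmic overhead~\cite{vN56,DO77,Pip85}. These constructions protect each bit separately, so logarithmically many well-placed faults defeat them. Spielman~\cite{Spi96} encoded the whole state of a parallel computation at once, and obtained a failure probability that is exponentially small in a power of the width.

\subsubsection{A Bound on the Total Number of Faults}
Kirienko~\cite{Kir70} and Uhlig~\cite{Uhl74} showed that for almost all Boolean functions, $2^{o(n)}$ faults can be corrected at no asymptotic cost, given a few reliable gates. Their results concern functions of complexity about $2^n/n$, and do not apply to a given small circuit. The bound of~\cite{KLM97} applies to every circuit, but it is multiplicative in $k$. Later work on short-circuit faults~\cite{KLR12,EHK22} limits the fraction of faults on each path instead.

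\subsubsection{A Bound on the Faults in Each Step}
G\'al and Szegedy~\cite{GS95} introduced adversaries that corrupt a fraction of each layer. Anshu, Breuckmann, Golowich, Nguyen and Vazirani~\cite{ABG26} simulate any computation on $W$ bits while $W^{1-o(1)}$ bits are corrupted in every step, with space and time overhead $2^{O((\log W)^{2/3})}$. Theirs is the closest work to ours. A constant fraction per step was recently obtained for quantum circuits~\cite{FT26}.

A guarantee of this kind is incomparable to ours. It covers an arbitrary set of $k$ faults only if it covers $k$ faults in one step, and then each of at least $\Delta$ steps has more than $k$ locations. We have found no general bound in the literature that avoids the term $k\Delta$.

Krishna and Z\'emor~\cite{KZ25} ask how small a circuit can be while remaining robust to many errors. They prove that codes supporting constant-depth gadgets for individual gates cannot have both constant rate and growing distance. Our simulation is not gate by gate. It also relies on counting gates, and not idle wires as they do. If every wire were a fault location at every time step, then every time slice would need more than $k$ locations.

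\subsection{Our Techniques}
\subsubsection{A Controller for Shallow Computations}
Let $B=2^{\Theta(\sqrt{\log s})}$, so that factors $B^{O(1)}$ are affordable. We store $B^d$ bits as a codeword of a tensor Reed--Solomon code, with one symbol at each processor of a $d$-dimensional grid. Axis-parallel lines correct their own errors, and this supports multiplication and routing~\cite{BGW88,Spi96,ABG26}. Correcting errors inside densely connected groups at each hop is also how sparse networks route around faults~\cite{CGO10,BMV24}. As in that literature~\cite{DPPU88}, we give up on a small set of \emph{doomed} processors, and the others compute exactly. Our doomed set is the closure used in~\cite{ABG26,KP25}. The resulting grid evaluates any circuit of size about $B^d$ and depth $B^{O(1)}$, and tolerates $B^{d-O(1)}$ faults.

\subsubsection{Delegating and Retrying}
Evaluating a long computation may require large depth, but checking its transcript does not. To evaluate $B^m$ gates, we cut them into $B$ consecutive blocks and build a controller with $4B$ \emph{helpers}. Each helper is a universal circuit for $B^{m-1}$ gates, constructed recursively. The controller calls them one after another. It gives each helper the first unfinished block, checks the answer, and moves on only if the answer is right.

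No helper is tied to a block, so destroying one only causes a delay. The adversary must destroy $B$ helpers to prevent completion. The size $S_m$ and tolerance $k_m$ then satisfy
\[
S_m\leq 4B\,S_{m-1}+(8B)^mB^{O(1)},\qquad k_m\geq\min\{B\,k_{m-1},\;B^{m-O(1)}\}.
\]
The factor $B^{O(1)}$ is lost only once, and there are $O(\sqrt{\log s})$ levels. Redoing a failed segment is a familiar idea in interactive coding~\cite{Sch96} and multiparty computation~\cite{HMP00}. Here it is applied recursively, in a circuit with fixed wiring and no reliable part.

\subsubsection{Making Progress Without Agreement}
A destroyed helper can return a word on the borderline of being accepted, so that the processors disagree about which block comes next. Their next request is then a mixture of two codewords, and even a fault-free helper may fail on it. If this could persist, the adversary could stall the computation cheaply. We cannot afford exact agreement, which takes more rounds than there are faults~\cite{FL82}.

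Instead we use a vote with three grades, in the spirit of graded broadcast~\cite{FM97}. It keeps the processors' counts of finished blocks within one of each other. Odd-numbered helpers are only asked for odd blocks, and even-numbered helpers only for even blocks. We show that in any two consecutive calls in which the smallest count does not advance, one request is unanimous, and it is for the block that is needed.

\section{Preliminaries}\label{sec:prelim}
\paragraph{Notations:} Logarithms are to base $2$, and all implicit constants are absolute. Until Section~\ref{sec:final} we fix a power of two $B\geq256$ and an integer $M\leq2\log B$. Let $q=8B$ and $\F=\F_q$, and let $H=\{h_1,\dots,h_B\}$ be an additive subgroup of $\F$. For a dimension $0\leq d\leq M$ we write $N=q^d$. We will often use
\begin{equation}\label{eq:basic}
8^d\leq B^6,\qquad B^d\geq B^{-6}N,\qquad dq+1\leq B^2 .
\end{equation}
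A \emph{line} is an axis-parallel line in $\F^d$. A \emph{codeword} is a polynomial function $\F^d\to\F$ of degree less than $B$ in each variable. An \emph{array} is a map $a\colon H^d\to\F$, and $\widehat a$ is the unique codeword that extends it. Distinct codewords differ in at least $(7B)^d$ points.

\subsection{Expanders}
The following is obtained by taking powers of constant-degree expanders, with loops added; see~\cite{HLW06,Alo21}.
\begin{fact}\label{fact:exp}
For every $\lambda\in(0,1/2]$ there is $Q\leq\lambda^{-O(1)}$ such that for every $N\geq1$ one can construct, in time $\mathrm{poly}(N,Q)$, a $Q$-regular multigraph on $N$ vertices with the following property. For all vertex sets $U,V$, of densities $\mu(U),\mu(V)$, a random directed edge $(u,v)$ satisfies
\[
\big|\Pr[u\in U,\,v\in V]-\mu(U)\mu(V)\big|\leq\lambda\sqrt{\mu(U)\mu(V)}.
\]
\end{fact}
We take $Q$ to be the degree for $\lambda=B^{-10}$, and set
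\[
\eta=B^{-13},\qquad \eps=\eta/Q=B^{-O(1)}.
\]

\subsection{Routing and Lookups}
\begin{fact}[\cite{Ben65}]\label{fact:benes}
Every permutation of $\F_2^a$ is a composition of at most $2a$ stages, each of which swaps some of the pairs $\{x,x+e\}$ for one basis vector $e$. The stages can be found in time $\mathrm{poly}(2^a)$.
\end{fact}

\begin{fact}\label{fact:lookup}
There is a circuit of size $R\cdot\mathrm{polylog}\,R$ and depth $\mathrm{polylog}\,R$ that, given a table of $R$ bits and $O(R)$ addresses, outputs the addressed bits.
\end{fact}
The circuit sorts the entries and queries together by address~\cite{Bat68}, copies each entry to the queries that follow it by a prefix computation~\cite{LF80}, and sorts back. We also use that Reed--Solomon codes can be decoded up to half their distance in polynomial time.

\section{Computing on a Grid of Faulty Processors}\label{sec:grid}
A \emph{procedure} in dimension $d$ is a circuit whose gates are partitioned among $N$ \emph{processors}, indexed by $\F^d$. A processor may read nodes of other processors. A procedure is \emph{cheap} if its depth, and the number of gates of each processor, are $B^{O(1)}$. A \emph{register} consists of one symbol of $\F$ at each processor. Updating a register means computing its new value with fresh gates.

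\subsection{Doomed Processors}
\begin{definition}
A set $\cD\subseteq\F^d$ is \emph{closed} if every line is either contained in $\cD$ or meets it in fewer than $B$ points.
\end{definition}

Bounds of the following kind appear in~\cite{BBLN18,KP25}. We include a short proof.
\begin{lemma}\label{lem:closure}
Every $Y\subseteq\F^d$ is contained in a closed set of size at most $8^d|Y|$.
\end{lemma}
\begin{proof}
Let $\cD$ be the set of common zeros of all codewords that vanish on $Y$. A codeword with $B$ zeros on a line vanishes on the line, so $\cD$ is closed. For $X\subseteq\F^d$, let $\rk(X)$ be the dimension of the space of restrictions of codewords to $X$. The same codewords vanish on $\cD$ and on $Y$, so $\rk(\cD)=\rk(Y)\leq|Y|$.

It remains to show that $\rk(X)\geq|X|/8^d$ for every $X$. This is clear for $d=0$. For $d>0$, slice $X$ by the last coordinate and take the $B$ largest slices. Together they contain at least $|X|/8$ points. By interpolation in the last variable, the restrictions of a codeword to the corresponding $B$ hyperplanes can be chosen independently. So $\rk(X)$ is at least the sum of the ranks of these slices, and the bound follows by induction.
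\end{proof}

In this section and the next, we fix an execution in which at most $\eps B^d$ processors contain a faulty gate. Lemma~\ref{lem:closure} gives a closed set $\cD$ that contains them, with $|\cD|\leq\eps N$. The processors in $\cD$ are \emph{doomed} and the others are \emph{sound}. A sound processor computes correctly from whatever it reads, and every line through it has fewer than $B$ doomed processors. When several procedures run on the same grid, we use one set $\cD$ for all of them.

We say that a register \emph{holds} an array $a$ if its symbol at every sound processor $v$ is $\widehat a(v)$.

\subsection{Correcting Errors}
\begin{lemma}\label{lem:sweep}
There is a cheap procedure $\Sweep$ with the following property. Let $f\colon\F^d\to\F$ be a polynomial of degree less than $2B$ in each variable. Suppose that a register equals $f(v)$ at all but fewer than $B^d$ of the sound processors $v$. Then after $\Sweep$ it holds $f|_{H^d}$.
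\end{lemma}
\begin{proof}
Let $Z(X)=\prod_{h\in H}(X-h)$. In step $i=1,\dots,d$, each processor reads the $q$ symbols on its line in direction $i$. It finds the polynomial of degree less than $2B$ that differs from them in fewer than $2B$ places. There is at most one, and if there is none it uses $0$. It reduces this polynomial modulo $Z$, and evaluates the result at its own position.

Let $f_i$ be $f$ reduced modulo $Z(X_1),\dots,Z(X_i)$, so that $f_d$ is the codeword extending $f|_{H^d}$. Call a sound processor $v$ \emph{wrong at time $i$} if its symbol after step $i$ is not $f_i(v)$. We claim that in this case at least $B^i$ processors that agree with $v$ in the last $d-i$ coordinates were wrong at time $0$. Taking $i=d$ proves the lemma.

The claim is trivial for $i=0$. Let $v$ be wrong at time $i>0$. Its line in direction $i$ has fewer than $B$ doomed processors. It must therefore have at least $B$ that were wrong at time $i-1$, since otherwise $v$ would have decoded the restriction of $f_{i-1}$. These $B$ processors have distinct $i$th coordinates. By induction they give $B$ disjoint sets, each of at least $B^{i-1}$ processors that were wrong at time $0$.
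\end{proof}

\subsection{Evaluating Shallow Circuits}
\begin{lemma}\label{lem:shallow}
Let $\Gamma$ be a circuit of size $B^{d+O(1)}$ and depth $B^{O(1)}$, whose inputs and outputs are the entries of some $\{0,1\}$-valued arrays. There is a cheap procedure such that if the input arrays are held at the start, then the output arrays are held at the end.
\end{lemma}
\begin{proof}
We first list some cheap operations on held arrays.
\begin{enumerate}
\item A fixed array is held by hard-wiring $\widehat a(v)$ into processor $v$.
\item Sums are computed locally.
\item For an entrywise product, each processor multiplies its two symbols, and then $\Sweep$ is run.
\item Let $e$ have a single nonzero coordinate, which lies in $H$. The array $x\mapsto a(x+e)$ extends to the codeword $v\mapsto\widehat a(v+e)$. A sound $v$ computes this symbol by decoding its line in the direction of $e$, which has fewer than $B$ errors.
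\end{enumerate}
Now let $z$ be a list of $2^a\leq B^{O(1)}$ held arrays, so that its entries are indexed by the $\F_2$-vector space $\F_2^a\times H^d$. A stage of Fact~\ref{fact:benes} has the form $z(x)\leftarrow z(x)+\beta(x)(z(x+e)-z(x))$ with $\beta$ fixed. Translation in $\F_2^a$ only renames registers, and translation in $H^d$ is operation~4. Hence any fixed permutation of the entries is cheap.

By inserting trees of copy gates, we may assume that $\Gamma$ has fan-out at most $2$. Assign its nodes to distinct entries of $z$, with the inputs in their given places. The wires form a bipartite multigraph of maximum degree $2$ between tails and heads, so they split into two matchings. Extend these to permutations $\pi_1,\pi_2$ of the entries, which send each gate to the nodes it reads. Every gate is a multilinear polynomial in these nodes. So there are fixed $\alpha_0,\dots,\alpha_4$ for which
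\[
z\leftarrow\alpha_0+\alpha_1\cdot(z\circ\pi_1)+\alpha_2\cdot(z\circ\pi_2)+\alpha_3\cdot(z\circ\pi_1)\cdot(z\circ\pi_2)+\alpha_4\cdot z
\]
updates all gates once and keeps the inputs unchanged. After $B^{O(1)}$ such updates every gate has its correct value. A last permutation moves the outputs into place.
\end{proof}

\section{Examining an Untrusted Word}\label{sec:check}
Lemma~\ref{lem:shallow} promises nothing when its inputs are far from codewords. In this section we show how the processors can recognize this case, and how they can act on a verdict that they may not all share.

\subsection{Testing Lines}
A line is \emph{bad} for a word $y\colon\F^d\to\F$ if the restriction of $y$ to it is not a polynomial of degree less than $B$. Tensor codes are known to be locally testable~\cite{BFL91,Vid15}. The weak form that we need has a direct proof.

\begin{lemma}\label{lem:test}
If at most $2\eta N$ points lie on bad lines, then $y$ differs from some codeword in fewer than $B^d$ points.
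\end{lemma}
\begin{proof}
By Lemma~\ref{lem:closure} and~\eqref{eq:basic}, the bad lines are contained in a closed set $X$ of size at most $2B^{-7}N$. This is less than $B^d$, and also at most $2^{-d}N/q=(4B)^d/q$. It therefore suffices to prove the following by induction on $d$: \emph{if $X$ is closed, contains every bad line, and has size at most $(4B)^d/q$, then $y$ agrees with a codeword outside $X$.}

For $d=0$ every word is a codeword. For $d>0$, slice $X$ by the last coordinate and take the $B$ smallest slices. They have total size at most $|X|/8$, and each is closed and has size at most $|X|/(7B)\leq(4B)^{d-1}/q$. By induction, on each of these $B$ hyperplanes $y$ agrees with a codeword outside $X$. Interpolate these to a codeword $c$ on $\F^d$, and let
\[
E=\{v\notin X: y(v)\neq c(v)\}.
\]
Consider a line in direction $d$ that misses the $B$ chosen slices. It is not bad, and $y=c$ at $B$ of its points, so $y=c$ on all of it. Thus $|E|\leq q|X|/8<(4B)^d$.

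On the other hand, take any line through a point of $E$. It is not contained in $X$, so it has fewer than $B$ points of $X$, and $y-c$ restricts to a nonzero polynomial of degree less than $B$. Hence it has at least $6B$ points of $E$. Applying this in the directions $1,\dots,d$ in turn shows that a nonempty $E$ has at least $(6B)^d$ points. So $E$ is empty.
\end{proof}

\subsection{A Vote with Three Grades}
\begin{lemma}\label{lem:vote}
There is a cheap procedure $\Vote$ in which each processor $v$ starts with a bit $x_v$ and ends with a grade $g_v\in\{0,1,2\}$, such that the following holds. Let $U$ be the set of processors that are doomed or have $x_v=0$.
\begin{enumerate}
\item If $|U|\leq B^2\eps N$, then every sound processor has grade $2$.
\item If some sound processor has a positive grade, then $|U|<2\eta N$.
\item If some sound processor has grade $2$, then every sound processor has a positive grade.
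\end{enumerate}
\end{lemma}
\begin{proof}
Place the graph of Fact~\ref{fact:exp}, with $\lambda=B^{-10}$, on the processors. In the procedure $\Poll(x)$, each processor takes the AND of the bits of its neighbors. The results are passed through $\Sweep$, and a processor outputs $1$ if it obtains the symbol $1$, and $0$ otherwise. Constants are codewords, so Lemma~\ref{lem:sweep} and~\eqref{eq:basic} give two properties.
\begin{enumerate}
\item[(a)] If $|U|\leq B^2\eps N$, then all sound processors output $1$. Indeed, at most $QB^2\eps N=B^{-11}N$ processors have a neighbor in $U$.
\item[(b)] If at least $\eta N$ sound processors have the bit $0$, then all sound processors output $0$. Indeed, by Fact~\ref{fact:exp}, at most a $\lambda^2/\eta=B^{-7}$ fraction of the processors have no neighbor among them.
\end{enumerate}
Compute $a=\Poll(x)$. Processor $v$ takes grade $2$ if $\Poll(a)$ is $1$ at $v$. Otherwise it takes grade $1$ if $\Sweep(a)$ is $1$ at $v$, and grade $0$ if not.

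The first item follows from two applications of (a). For the second, suppose that $|U|\geq2\eta N$. As $\eps\leq\eta$, property (b) shows that $a$ is $0$ at all sound processors. Then so are $\Poll(a)$ and $\Sweep(a)$. For the third, suppose that a sound processor has grade $2$. By (b), fewer than $\eta N<B^d$ sound processors have $a_v=0$. Hence $\Sweep(a)$ is $1$ at all sound processors.
\end{proof}

\section{Evaluating Deep Circuits}\label{sec:rec}
A helper does not know in advance which part of the computation it will perform. We therefore construct a circuit that receives the description of its task as part of its encoded input.

\subsection{Programs}
Order $H$ as $h_1<\dots<h_B$, and order $H^m$ lexicographically with the last coordinate most significant.
\begin{definition}
A \emph{program} $\Pi$ of level $m$ assigns an instruction to each position of $H^m$. An instruction consists of a binary Boolean operation and two operands. An operand is a constant bit or a pointer to an earlier position. Executing the instructions in order gives a Boolean array $\val(\Pi)$. For $r\leq m$, the program is \emph{$r$-flat} if no pointer joins two positions that agree in the last $m-r$ coordinates.
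\end{definition}
Every program is $0$-flat, and an $r$-flat program of level $r$ has no pointers. Flatness is used only for the depth bound. We write each instruction with $w=O(M\log B)$ bits. A program is then a list of $w$ Boolean arrays, with encoding $\widehat\Pi\colon\F^m\to\F^w$.

For $m\geq 1$, the $j$th \emph{block} consists of the positions whose last coordinate is $h_j$. Let $z_j$ be the $j$th block of $\val(\Pi)$, viewed as an array on $H^{m-1}$. Let $\Pi^{(j)}$ be the program of level $m-1$ obtained from the $j$th block of $\Pi$ by replacing each pointer to an earlier block with the value it points to. Then $\val(\Pi^{(j)})=z_j$. If $\Pi$ is $r$-flat with $r<m$, then so is $\Pi^{(j)}$.

Fact~\ref{fact:lookup} gives the following circuits, of size $B^{m+O(1)}$ and depth $B^{O(1)}$.
\begin{itemize}
\item $\Sub_j$ maps $(\Pi,z_1,\dots,z_{j-1})$ to $\Pi^{(j)}$.
\item $\Chk$ takes a program $\Pi'$ of level $m-1$ and a Boolean array $z$. It outputs the all-$1$ array if $z=\val(\Pi')$, and the all-$0$ array otherwise. It looks up all operands in $z$ and verifies all instructions in parallel.
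\end{itemize}

\subsection{The Recursive Construction}
\begin{lemma}\label{lem:rec}
For all $0\leq r\leq m\leq M$ there is a circuit $\cA_m$, of size $q^mB^{O(1)}$ and depth $(4B)^{m-r}B^{O(1)}$, that maps words $\F^m\to\F^w$ to words $\F^m\to\F$ and has the following property. Let $\Pi$ be an $r$-flat program of level $m$. Suppose that the input differs from $\widehat\Pi$ in at most $\eps q^m$ points, and that at most $\eps B^{m-1}$ gates are faulty. Then the output differs from $\widehat{\val(\Pi)}$ in at most $\eps q^m$ points.
\end{lemma}
\begin{proof}
We fix $r$ and use induction on $m$.

\paragraph{The base case:} For $m=r$, we use a grid of dimension $r$. Each processor reads its own point of the input. Since $\eps q^r<B^r$, applying $\Sweep$ to each of the $w$ registers makes them hold $\Pi$. There are no pointers, so Lemma~\ref{lem:shallow} computes $\val(\Pi)$. Each processor outputs its symbol, and only the doomed ones can be wrong.

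\paragraph{The controller:} For $m>r$, the circuit $\cA_m$ consists of a grid of dimension $d=m-1$ and $4B$ copies of $\cA_{m-1}$, called helpers. At most $\eps B^d$ processors contain a faulty gate, so Sections~\ref{sec:grid} and~\ref{sec:check} apply. We use one doomed set for the entire execution of this grid.

Processor $v$ begins by reading the input at $(v,h_1),\dots,(v,h_B)$. The restriction of $\widehat\Pi$ to the hyperplane $X_m=h_j$ is the encoding of the $j$th block of $\Pi$. At most $\eps qN<B^d$ processors read an error. So after applying $\Sweep$ to each register, all blocks of $\Pi$ are held. The processors also keep registers $R_1,\dots,R_B$, and each processor $v$ keeps a counter $c_v\in\{0,\dots,B\}$. These all start at $0$.

Below, to \emph{compute $P_j$} means to run the procedure of Lemma~\ref{lem:shallow} for $\Sub_j$ on $\Pi$ and the current contents of $R_1,\dots,R_{j-1}$, and to store the result in registers $P_j$.

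\begin{mdframed}
For each round $\tau=1,\dots,4B$:
\begin{enumerate}
\item Compute $P_1,\dots,P_B$. Processor $v$ lets $j_v$ be the element of $\{c_v,c_v+1\}$ with the same parity as $\tau$. It supplies its symbols of $P_{j_v}$ as point $v$ of the input of helper $\tau$, or zeros if $j_v\notin\{1,\dots,B\}$. Let $y\colon\F^d\to\F$ be the output of this helper.
\item Copy $y$ into a register $Y$ and apply $\Sweep$. Raise $Y$ entrywise to the power $q-1$, using the product operation from the proof of Lemma~\ref{lem:shallow}.
\item For $j=1,\dots,B$ in turn:
\begin{enumerate}
\item Compute $P_j$ again, and run the procedure of Lemma~\ref{lem:shallow} for $\Chk$ on $(P_j,Y)$.
\item Processor $v$ sets $x_v=1$ if and only if $c_v\geq j-1$, its symbol of the output of $\Chk$ is $1$, and none of the lines through $v$ is bad for $y$. It reads these lines directly from the helper.
\item Run $\Vote$. If $g_v\geq1$, processor $v$ copies its symbol of $Y$ into $R_j$ and sets $c_v\leftarrow\max(c_v,j-1)$. If $g_v=2$, it also sets $c_v\leftarrow\max(c_v,j)$.
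\end{enumerate}
\end{enumerate}
Finally, processor $v$ finds the polynomial of degree less than $B$ whose value at $h_j$ is its symbol of $R_j$, for all $j$. It outputs the values of this polynomial on the line $\{v\}\times\F$.
\end{mdframed}

The power in step 2 turns any held array into a held Boolean array, and leaves Boolean arrays unchanged. The analysis rests on two claims, proved in Section~\ref{sec:claims}. The first makes no assumption about the helpers.

\begin{claim}\label{claim:safe}
Initially, and after every iteration of step 3:
\begin{enumerate}
\item If some sound processor has $c_v\geq j\geq1$, then $R_j$ holds $z_j$.
\item The counters of any two sound processors differ by at most $1$.
\end{enumerate}
\end{claim}

Let $J$ denote the smallest counter of a sound processor. It never decreases. Call a helper \emph{broken} if it has more than $\eps B^{m-2}$ faulty gates.

\begin{claim}\label{claim:live}
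Suppose that $J<B$ at the start of round $\tau$, that $\tau\equiv J+1\pmod2$, and that helper $\tau$ is not broken. Then $J$ increases during round $\tau$.
\end{claim}

\paragraph{Correctness:} There are at most $\eps B^{m-1}$ faults, so fewer than $B$ helpers are broken. Split the rounds into $2B$ consecutive pairs. More than $B$ pairs have no broken helper. In each such pair $J$ increases, unless it already equals $B$. Indeed, if $J$ stayed constant, one of the two rounds would have the parity of $J+1$, contradicting Claim~\ref{claim:live}.

So $J=B$ at the end, and by Claim~\ref{claim:safe} each $R_j$ holds $z_j$. Every sound processor $v$ then outputs the restriction of $\widehat{\val(\Pi)}$ to $\{v\}\times\F$. The doomed processors account for at most $q\cdot\eps N=\eps q^m$ points.

\paragraph{Size and depth:} The controller runs $B^{O(1)}$ cheap procedures. Hence there is an absolute constant $c$ for which the size $S_m$ and depth $T_m$ satisfy $S_r\leq q^rB^c$, $T_r\leq B^c$, and
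\[
S_m\leq4B\,S_{m-1}+q^mB^c,\qquad T_m\leq4B\,T_{m-1}+B^c.
\]
Since $4B=q/2$, we get $S_m\leq2q^mB^c$ and $T_m\leq2(4B)^{m-r}B^c$.
\end{proof}

\subsection{Proofs of the Claims}\label{sec:claims}
\begin{proof}[Proof of Claim~\ref{claim:safe}]
Both statements hold initially. Assume that they hold before iteration $j$ of some round. If all sound processors get grade $0$, then none of them changes its counter or $R_j$. Otherwise, the set $U$ of Lemma~\ref{lem:vote} has size less than $2\eta N$.

We first show that $Y$ holds $z_j$. Every point on a bad line of $y$ belongs to $U$. By Lemmas~\ref{lem:test} and~\ref{lem:sweep}, the register $Y$ therefore holds some Boolean array $z$. Pick a processor $u\notin U$. It is sound and $c_u\geq j-1$, so $R_1,\dots,R_{j-1}$ hold $z_1,\dots,z_{j-1}$. By Lemma~\ref{lem:shallow}, $P_j$ holds $\Pi^{(j)}$, and the output of $\Chk$ on $(\Pi^{(j)},z)$ is held. This output is a constant array, whose encoding is the same constant, and its symbol at $u$ is $1$. Hence $z=z_j$.

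It follows that every sound processor $v$ that writes to $R_j$ writes $\widehat{z_j}(v)$. In particular, if $R_j$ held $z_j$ before, then it still does. Raising counters to $j-1\leq c_u$ does not change the largest sound counter. So both statements are preserved if no sound processor has grade $2$.

If some sound processor has grade $2$, then all of them have positive grades. They all write to $R_j$, which now holds $z_j$. This gives the first statement. If the sound counters were between $J$ and $J+1$, they are now between $\max(J,j-1)$ and $\max(J+1,j)$. This gives the second.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:live}]
Let $J$ be the value at the start of the round. By Claim~\ref{claim:safe}, the registers $R_1,\dots,R_J$ hold $z_1,\dots,z_J$ throughout the round. Thus $P_{J+1}$ holds $\Pi^{(J+1)}$ whenever it is computed. Each sound processor has $c_v\in\{J,J+1\}$ in step 1. In both cases $J+1\in\{c_v,c_v+1\}$, so $j_v=J+1$.

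The input of the helper therefore differs from $\widehat{\Pi^{(J+1)}}$ only at the doomed processors, of which there are at most $\eps N$. By the induction hypothesis of Lemma~\ref{lem:rec}, $y$ differs from $\widehat{z_{J+1}}$ in at most $\eps N$ points. So $Y$ holds $z_{J+1}$. Every bad line contains one of these points, so at most $dq\eps N$ points lie on bad lines.

In iteration $j=J+1$, every sound processor has $c_v\geq j-1$ and obtains the symbol $1$ from $\Chk$. Hence $|U|\leq(dq+1)\eps N\leq B^2\eps N$. By Lemma~\ref{lem:vote}, all sound processors get grade $2$, and their counters become at least $J+1$.
\end{proof}

\section{The Final Circuit}\label{sec:final}
We now choose the parameters and apply Lemma~\ref{lem:rec} to a program that describes the given circuit.

\subsection{Proof of Theorem~\ref{thm:main}}
\paragraph{Parameters:} Let $c\geq13$ be an absolute integer constant with $1/\eps\leq B^c$. Set
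\[
b=\lceil\sqrt{\log s}\,\rceil,\qquad B=2^b,\qquad M=b+c+1.
\]
For large $s$ we have $B\geq256$ and $M\leq2b$, as required. Also $s\leq B^b\leq2sB^2$, and so
\begin{equation}\label{eq:params}
\eps B^{M-1}\geq s,\qquad B^M\geq sB^{14},\qquad q^M\leq sB^{O(1)}.
\end{equation}

\paragraph{The code:} Place $x\in\{0,1\}^s$ in the first $s$ entries of an array on $H^M$, with zeros elsewhere. Let $\Enc(x)$ be the codeword $\widehat x$, with each symbol written as $\log q$ bits in a basis of $\F$ over $\F_2$. This code is linear, its length is $sB^{O(1)}$, and its distance is at least $(7B)^M$. Set $t=B^M-1$.

\paragraph{The program:} Divide the nodes of $C$ into $\Delta+1\leq s$ layers by depth. Let $r\geq0$ be the largest integer with $B^r(\Delta+1)\leq s$. Pad each layer with dummy nodes to a multiple of $B^r$, which gives at most $2s$ nodes. List the layers in order, and pad the list to length $B^M$. Each gate becomes an instruction, and the $i$th input node becomes an instruction that returns the constant $x_i$. The result is an $r$-flat program $\Pi_x$ of level $M$. Each bit of $\Pi_x$ is a constant or a bit of $x$, and $C(x)$ occupies fixed positions of $\val(\Pi_x)$.

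\paragraph{The circuit:} The circuit $C^*$ consists of $\cA_M$ and a grid of dimension $M$. The grid applies $\Sweep$ to the input, computes $\Pi_x$ by Lemma~\ref{lem:shallow}, and passes it to $\cA_M$. It then applies $\Sweep$ to the answer, extracts the zero-padded array $C(x)$ by Lemma~\ref{lem:shallow}, and outputs its symbols.

\paragraph{Correctness:} By Lemma~\ref{lem:closure} and~\eqref{eq:params}, at most $8^Ms\leq\eps q^M$ processors are doomed. The input has fewer than $B^M$ wrong symbols, so after the first $\Sweep$ the grid holds $x$, and afterwards it holds $\Pi_x$. The input of $\cA_M$ is then wrong in at most $\eps q^M$ points, and $\cA_M$ has at most $s\leq\eps B^{M-1}$ faults. By Lemma~\ref{lem:rec}, its answer differs from $\widehat{\val(\Pi_x)}$ in at most $\eps q^M<B^M$ points. So the grid holds $\val(\Pi_x)$, and then $C(x)$. The number of wrong output bits is at most $8^Ms\log q\leq sB^7\leq t$.

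\paragraph{Size and depth:} The size is $q^MB^{O(1)}=sB^{O(1)}$. By the choice of $r$ we have $B^{r+1}>s/(\Delta+1)$. Hence the depth is at most
\[
(4B)^{M-r}B^{O(1)}\leq4^M\cdot\frac{B^{M+1}(\Delta+1)}{s}\cdot B^{O(1)}=\Delta B^{O(1)}.
\]
The expanders, the routing stages and the hard-wired codewords are all computable in time $\mathrm{poly}(s)$. Since $B=2^{O(\sqrt{\log s})}$, the theorem follows.\qed

\subsection{Proofs of the Corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:self}]
For the lower bound, appending a linear-size majority circuit shows that $L(f)=O(L_k(f))$. Next, fix $i$ and two inputs $x,x'$ that differ only in $x_i$ and have $f(x)\neq f(x')$. If at most $k$ gates read $x_i$, the adversary can give them, on input $x$, their values on $x'$. Then every gate has its value on $x'$, which is impossible. So each variable is read by more than $k$ gates, and there are at least $kn/2$ gates.

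For the upper bound, apply the construction above with $s=L(f)+k$, increased to a large constant if necessary. We add a stage that encodes $x$. Let $d$ be the least integer with $B^d>8^Mk$. Then $d\leq M$ by~\eqref{eq:params}, and $q^d\leq kB^{O(1)}$. For each $u\in\F^d$, a separate group of gates computes $\widehat x(u,\cdot)$ on $\F^{M-d}$, as follows. For $h\in H^{M-d}$, the symbol $\widehat x(u,h)$ is a fixed linear combination of the variables placed in $H^d\times\{h\}$. Computing all these symbols takes $O(n+B^{M-d})$ field operations. Extending them one coordinate at a time takes $O(MBq^{M-d})$ more. The whole stage has size $(q^dn+q^M)B^{O(1)}=(kn+s)B^{O(1)}$. The $k$ faults spoil at most $kq^{M-d}<B^M$ symbols, which the first $\Sweep$ corrects.

We also change the last use of Lemma~\ref{lem:shallow}, so that it produces the constant array $f(x)$. Every sound processor then has the bit $f(x)$, and at most $8^Mk$ processors are doomed. Let $R_0$ be the least power of two that is at least $8^{M+1}k$, and output the bits of any $R_0$ processors. At most $R_0/8$ of them are wrong.
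\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:short}]
We use a gadget of~\cite{KLM97}. Let $G_1$ be an AND gate, and let $G_{2j}(a,a')=G_j(G_j(a,a'),G_j(a,a'))$, with three separate copies of $G_j$. A copy with equal inputs is correct under any short-circuit faults. So $G_{2j}$ fails only if two of its three copies fail, and it takes $j$ faults to make $G_j$ fail. The size of $G_j$ is $j^{\log3}$, and the same works for OR. Thus the majority of a constant number of bits can be computed under $j$ short-circuit faults with $O(1+j^{\log3})$ gates.

Start from the $R_0$ outputs in the previous proof, and repeatedly halve their number. Suppose that we have $R\geq2$ bits, of which at most $R/8$ are wrong. Place on them the graph of Fact~\ref{fact:exp} with $\lambda=1/8$. The fraction of vertices for which at least half the neighbors are wrong is at most $\lambda^2(1/8)/(3/8)^2<1/32$. For $R/2$ of the vertices, compute the majority of the neighbors with a gadget that tolerates $\lfloor32k/R\rfloor$ faults. Fewer than $R/32$ gadgets have more faults than this. So at most $R/16$ of the $R/2$ new bits are wrong.

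When one bit remains, it is correct. Summing over powers of two $R\leq R_0$, the added size is $\sum_R O\big(R+R(k/R)^{\log3}\big)=O(R_0+k^{\log3})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:noise}]
For small enough $p_0$, every circuit has a $p$-noisy version, of polynomially related size, that errs with probability at most $1/10$ on each input~\cite{DO77,Pip85}. Let $S$ be the size of $C^*$. Represent each node of $C^*$ by a bundle of $R=O(\log S)$ bits, with $R$ odd, and define the value of a bundle to be its majority. An input node is represented by $R$ wires from that input.

For a gate $g$, each bit of its bundle is computed by a separate noisy circuit. This circuit takes the majorities of the bundles that $g$ reads, and applies $g$. Conditioned on all earlier bundles, these $R$ circuits err independently. For a suitable $R$, the value of the new bundle is therefore inconsistent with $g$ with probability at most $S^{-2}$.

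The values of the bundles form an execution of $C^*$ on $\Enc(x)$. It has at least $s$ faulty gates with probability at most $S^s\cdot S^{-2s}\leq2^{-s}$. Otherwise, by Theorem~\ref{thm:main}, taking majorities of the output bundles and decoding $\Enc$ gives $C(x)$. The size is $S\cdot\mathrm{polylog}\,S$.
\end{proof}

\end{document}
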